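\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\title{Infinite time blow-up and its sharp rate for 2-equivariant Schr\"odinger maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q55, 35B44}
\begin{document}

\begin{abstract}
We study Schr\"odinger maps from $\R^{2+1}$ to $\mathbb{S}^2$ in the 2-equivariant class, at energies just above that of the harmonic map. Such a solution stays close to a harmonic map with length scale $\lambda(t)$ and rotation angle $\alpha(t)$. We prove that these parameters can move arbitrarily far, as Bejenaru, Pillai and Tataru expected, and we determine how fast the scale can move. First, every path with
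$$\frac{|\lambda_0'(t)|}{\lambda_0(t)}+|\alpha_0'(t)|\le \frac{C}{t\log^{\mu}t},\qquad \mu>\frac12,$$
is followed asymptotically by a solution. This gives infinite time blow-up, unbounded spreading, and eternal oscillation. Second, a monotone function $\lambda_0$ with $|\lambda_0'|\le C\lambda_0/t$ is the scale of a solution, up to powers of $\log t$, if and only if
$$\int^{\infty}|\log\lambda_0(t)|\,\frac{\log\log t}{t\log^2t}\,dt<\infty .$$
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the energy critical Schr\"odinger map equation
\begin{equation}\label{sm}
\partial_tu=u\times\Delta u,\qquad u:\R\times\R^2\to\mathbb{S}^2\subset\R^3=\C\times\R ,
\end{equation}
which conserves $E(u)=\frac12\int|\nabla u|^2$. For $V\in\R^3$ we write $V=(V^\perp,V_3)$, and we put $\kk=(0,1)\in\C\times\R$. A map is $m$-equivariant if, in polar coordinates $(r,\phi)$,
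$$u=(e^{im\phi}v^\perp(r),v_3(r)).$$
We take $m=2$. Let $\Sigma$ be the set of finite energy 2-equivariant maps with $v(0)=-\kk$ and $v(\infty)=\kk$, equipped with the $\dot H^1$ distance. The minimum of $E$ on $\Sigma$ is $8\pi$, and the minimizers are the solitons
$$Q_{\lambda,\alpha}=\left(e^{i(2\phi+\alpha)}\frac{2\lambda^2r^2}{r^4+\lambda^4},\ \frac{r^4-\lambda^4}{r^4+\lambda^4}\right),\qquad \lambda>0,\ \alpha\in\R .$$
There is $\eta_0>0$ such that a solution in $\Sigma$ with $E(u)\le 8\pi+\eta_0$ satisfies
$$\|u(t)-Q_{\lambda(t),\alpha(t)}\|_{\dot H^1}^2\le C(E(u)-8\pi)$$
for continuous functions $\lambda,\alpha$, see \cite{gkt1}. We fix a definition of these functions in Lemma \ref{ell}.

We are concerned with the behavior of $\lambda$ and $\alpha$ as $t\to\infty$. For $m\ge3$, the analogous parameters converge \cite{gkt2,gnt}. For $m=1$, the scale can vanish in finite time \cite{mrr,per}. The case $m=2$ was left open in \cite{gnt}. Bejenaru, Pillai and Tataru \cite{bpt} proved that these solutions are global, and bounded the growth of $\lambda^{\pm1}$ by a small power of $t$. They expected that solutions can move arbitrarily far along the soliton family. As far as we know, no such solution has been constructed, and the fastest possible motion has not been identified. Our first theorem gives the construction.

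\begin{theorem}\label{thm1}
Let $\mu>\frac12$, and let $\lambda_0>0$ and $\alpha_0$ be real $C^1$ functions on $[100,\infty)$ with
$$\frac{|\lambda_0'(t)|}{\lambda_0(t)}+|\alpha_0'(t)|\le \frac{C}{t\log^{\mu}t}.$$
For each $0<\eta\le\eta_0$, there exist a solution $u\in C(\R;\Sigma)$ of \eqref{sm} with $E(u)<8\pi+\eta$, and a solution $u_L\in C(\R;\dot H^1(\R^2;\C))$ of $i\partial_tu_L+\Delta u_L=0$, such that, as $t\to\infty$,
$$\|u(t)-Q_{\lambda_0(t),\alpha_0(t)}-(u_L(t),0)\|_{\dot H^1}\to0,\qquad \frac{\lambda(t)}{\lambda_0(t)}\to1,\qquad \alpha(t)-\alpha_0(t)\to0 .$$
\end{theorem}

The next two theorems determine the fastest possible motion of the scale.

\begin{theorem}\label{thm2}
Every solution $u\in C(\R;\Sigma)$ with $E(u)\le8\pi+\eta_0$ satisfies
$$\int_{100}^\infty\ \sup_{0\le s\le t}\big(|\log\lambda(s)|+|\alpha(s)|\big)\,\frac{\log\log t}{t\log^2t}\,dt<\infty .$$
In particular, $|\log\lambda(t)|+|\alpha(t)|=o(\log t/\log\log t)$.
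\end{theorem}

\begin{theorem}\label{thm3}
Let $\lambda_0\in C^1([100,\infty))$ be positive and monotone, with $|\lambda_0'(t)|\le C\lambda_0(t)/t$, and let $0<\eta\le\eta_0$. The following are equivalent.

\emph{(i)} There is a solution $u\in C(\R;\Sigma)$ with $E(u)<8\pi+\eta$ such that, for some $C'$ and all large $t$,
$$\frac{\lambda_0(t)}{\log^{C'}t}\le\lambda(t)\le\lambda_0(t)\log^{C'}t .$$

\emph{(ii)} We have
\begin{equation}\label{crit}
\int_{100}^{\infty}|\log\lambda_0(t)|\,\frac{\log\log t}{t\log^2t}\,dt<\infty .
\end{equation}
\end{theorem}

\noindent\emph{Remark} 1. Theorem \ref{thm1} applies to $\lambda_0=\log^{b}t$ for all real $b$, and to $\lambda_0=\exp(\pm\log^{\sigma}t)$ for $0<\sigma<\frac12$. It also applies to any $C^1$ curve in the $(\log\lambda,\alpha)$ plane, traversed with arc length $\log\log t$. Thus there is a solution whose parameters accumulate at every point of the soliton family. After a time translation, a rescaling and a rotation, the theorem shows that $Q_{1,0}$ is unstable in $\Sigma$.

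\medskip
\noindent\emph{Remark} 2. In the sense of Theorem \ref{thm3}, the scale $\exp(\pm\log^\sigma t)$ occurs for every $\sigma<1$, and
$$\lambda_0(t)=t^{\pm1/(\log\log t)^a},\qquad a\ge0,$$
occurs exactly when $a>2$. For the 2-equivariant corotational harmonic map heat flow, the formula of \cite{gnt} gives $\log\lambda=o(\sqrt{\log t})$. The faster motion found here is caused by radiation which refocuses at late times.

\medskip
\noindent\emph{Remark} 3. We do not claim regularity beyond the energy space for the solutions. We also do not decide whether $\mu>\frac12$ is needed for the exact asymptotics in Theorem \ref{thm1}.

\medskip
We now place these results among earlier ones. Below the soliton energy, scattering for equivariant solutions is studied in \cite{bikt}. For $m=1$, instability of the soliton was proved in \cite{bt}, and finite time blow-up solutions were constructed in \cite{mrr,per} and, with quantized rates, in \cite{jxyz}. Infinite time bubble towers for $m\ge3$ are constructed in \cite{yin}. There the motion comes from the interaction of several bubbles, so the energy is far from minimal. For $m=2$, the work \cite{gnt} exhibits concentration, spreading and oscillation for the heat flow, in a class of maps with no rotation. The work \cite{bpt} also proves dispersive bounds, and stability of the soliton in a topology slightly stronger than $\dot H^1$.

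Our starting point is an idea of Pillai \cite{pil}, who constructed infinite time blow-up for 1-equivariant wave maps. He treats the scale as given, and the free radiation as the unknown in the modulation equation, and then builds the solution backwards from $t=\infty$. See also \cite{jlr} for finite time blow-up with prescribed radiation. In \cite{pil}, the radiation is found by inverting a sine transform. Here the inverse problem is nonlinear, because the scale is coupled to an unstable rotation. The same instability produces the rates in Theorem \ref{thm3}.

\subsection{Other borrowed ideas}
The gauge in Section \ref{notation} is that of \cite{csu,gkt1}. Normal form corrections to the modulation parameters are used in \cite{gnt,bpt}, and the analysis in \cite{bpt} also rests on a nonlinear system for $(\lambda,\alpha)$. The bound \eqref{pX} and global existence are due to \cite{bpt}. We include short proofs, since we need the linear estimate behind them. Bounded functions of the dilation generator, and their positive commutators, appear in \cite{sof}; see also \cite{kato}. Compactness of backward solutions goes back to \cite{merle}, and its combination with Brouwer's theorem appears in \cite{cmm}. Rotational instability for $m=1$ is discussed in \cite{bw,mrr}.

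\section{Notation}\label{notation}
We regard the profile $v$ as a function of $x=\log r$, and use $r$ and $e^x$ interchangeably. The norm of $L^2(dx)$ is $\|\cdot\|$, and $L^s_*=L^s(e^{-2x}dx)$. For a time interval $I$, the norm of $L^s(I\times\R,e^{-2x}dx\,dt)$ is $\|\cdot\|_s$, and
$$\|g\|_{\cX(I)}=\sup_{t\in I}\|g(t)\|+\|g\|_2+\|g\|_4,\qquad \|F\|_{\cY(I)}=\inf_{F=F_1+F_2}\big(\|F_1\|_2+\|F_2\|_{4/3}\big).$$
We write $\osc_If=\sup_{s,t\in I}|f(s)-f(t)|$ and $D_l=[e^{2^l},e^{2^{l+1}}]$. We also set
$$g^*(x)=\int_\R e^{-\frac32|x-y|}|g(y)|\,dy,\qquad \cH g(x)=\int_x^\infty e^{2(x-y)}g(y)\,dy .$$
By Young's inequality, both operations are bounded on $L^s_*$ for $2\le s<\infty$. Moreover,
\begin{equation}\label{star}
\|g^*\|+\|g^*\|_{L^\infty}\lesssim\|g\|,\qquad g^*(x)\le e^{\frac32|x-y|}g^*(y).
\end{equation}

The soliton parameters are combined into $\Phi=2\xi+i\alpha$, where $\xi=\log\lambda$. The profile of $Q_{\lambda,\alpha}$ is
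$$Q=\big(e^{i\alpha}\operatorname{sech}2(x-\xi),\ \tanh2(x-\xi)\big).$$
For a map in $\Sigma$, let $\pp=v_x-2(\kk-v_3v)$. Then $E=8\pi+\pi\|\pp\|^2$, and \eqref{sm} reads
\begin{equation}\label{vt}
v_t=e^{-2x}v\times(\pp_x-2v_3\pp)=\partial_x(e^{-2x}v\times\pp)+O(e^{-2x}|\pp|).
\end{equation}
Throughout, $\|\pp\|\le\epsilon$, where $\epsilon=(\eta_0/\pi)^{1/2}$ is a small absolute constant. We use the following local theory.

\begin{theorem}[\cite{gkt2}]\label{lwp}
If $\epsilon$ is small, there is $c>0$ with the following property. For $u_0\in\Sigma$ with $\|\pp\|\le\epsilon$ and scale $\lambda$, equation \eqref{sm} has a unique solution $u\in C([-c\lambda^2,c\lambda^2];\Sigma)$ with $u(0)=u_0$. It conserves energy, and depends continuously on $u_0$. If $u_0\in\dot H^2$, then $u$ is also continuous in $\dot H^2$.
\end{theorem}

We call a solution \emph{regular} if its data are in $\dot H^2$. Such data are dense, and a regular solution has $e^{-x}\pp\in C_tH^1_x$.

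In the stereographic coordinate $w=v^\perp/(1+v_3)$, the soliton is $w_Q=e^{\Phi}/r^2$, the vector $\pp$ becomes $P=w_x+2w$, and \eqref{sm} becomes
\begin{equation}\label{weq}
w_t=ie^{-2x}\Big(P_x-2P-\frac{2\bar w(w_x-2w)}{1+|w|^2}P\Big).
\end{equation}

Finally, let $e$ be the unit tangent field along $v$ which is parallel in $x$ and tends to $(1,0)$ as $x\to\infty$. To a tangent vector $V$ we assign the number $V\cdot e+iV\cdot(v\times e)$. Let $p$, $\nu$, $p_0$ be the numbers assigned to $\pp$, $\kk-v_3v$, $v_t$, and let $S=e_t\cdot(v\times e)$. Then $|\nu|=|v^\perp|$, $p_0=ie^{-2x}(p_x-2v_3p)$, and
\begin{equation}\label{frame}
\nu_x=-v_3(p+2\nu),\qquad \partial_xv_3=\re(\bar\nu(p+2\nu)),\qquad \nu_t+iS\nu=-v_3p_0 .
\end{equation}
The compatibility conditions are $(\partial_t+iS)(p+2\nu)=\partial_xp_0$ and
$$S_x=-\im\big(\overline{(p+2\nu)}\,p_0\big)=-e^{-2x}\partial_x\big(\tfrac12|p|^2+2\re(\bar\nu p)\big),\qquad S|_{x=\infty}=0 .$$
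With $H_0=-\partial_xe^{-2x}\partial_x$, they give
\begin{equation}\label{peq}
ip_t=H_0p+e^{-2x}Up,\qquad U=4(1-v_3)+W,\qquad W=-\tfrac12|p|^2+\cH\big(|p|^2+4\re(\bar\nu p)\big),
\end{equation}
and $e^{2x}S=W-2\re(\bar\nu p)$. If $v\ne-\kk$ on $[x,\infty)$, comparison of $e$ with the coordinate frame gives
\begin{equation}\label{Theta}
p=\frac{2e^{-i\Theta}P}{1+|w|^2},\qquad \nu=-\frac{2e^{-i\Theta}w}{1+|w|^2},\qquad \Theta(x)=\int_x^\infty\frac{\im(\bar\nu p)}{1+v_3}\,dy .
\end{equation}

\section{Overview of the proof}
This section is informal, and nothing in it is used later.

\medskip
\noindent\textbf{Part 1: The modulation equation.} Suppose that $w\approx e^\Phi/r^2+w_L$, where $w_L$ is a free wave with $w_L\approx\beta(t)r^2$ near the origin. Pairing the equation with the zero mode gives
\begin{equation}\label{model}
\Phi'=e^{-i\alpha}b(t),\qquad b=\frac{32i}{\pi}\beta .
\end{equation}
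For general finite energy radiation, $b$ is rough. In Section \ref{modsec}, we therefore correct $\Phi$ by the radiation in the region $r<e^X$, through an ordinary differential equation in $X$. The error in the corrected equation is integrable in time, up to a factor which is exponential in the size of the correction. Balancing this loss against the number of subintervals in a partition gives Theorem \ref{thm2}.

\medskip
\noindent\textbf{Part 2: Choosing the radiation.} In Section \ref{ansatz}, we prescribe $w_L$ at a large final time, and justify \eqref{model}. In Section \ref{choose}, we choose $w_L$. A wave of amplitude $a$ at length scale $\sqrt t$ has energy $|a|^2$, and moves $\Phi$ by about $e^{-i\alpha}a$. Superposing such waves gives Theorem \ref{thm1}. Their phases must match the unknown angle $\alpha$, and this is arranged by Brouwer's theorem.

For Theorem \ref{thm3}, we use bursts which focus at a late time $s$, and have amplitude $\kappa$ on each of about $n=\log s$ dyadic scales. With $K\approx\kappa n$, a burst has energy about $K^2/n$. It moves $\Phi$ by $K$ as it arrives. In the linear approximation, it undoes this as it leaves. However, it also rotates the soliton by about $\kappa$ at time $s$, and \eqref{model} amplifies the rotation by $e^K$. When $K$ is a suitable multiple of $\log n$, a permanent change of size $\log n$ in $\log\lambda$ remains. The energy per unit change is then $\log n/n$, which accounts for \eqref{crit}.

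\medskip
\noindent\textbf{Part 3: Passing to the limit.} Section \ref{limit} shows that the solutions from Part 2 converge in the energy space as the final time tends to infinity.

\section{The modulation equation}\label{modsec}
\subsection{Definition of $\lambda$ and $\alpha$}
Fix an even, nonnegative, nonzero $\varphi\in C_c^\infty((-1,1))$.

\begin{lemma}\label{ell}
For a map in $\Sigma$ with $\|p\|\le\epsilon$, there is a unique $\xi$ with $\int v_3\,\varphi(x-\xi)dx=0$. Let $\alpha=\arg\int v^\perp\varphi(x-\xi)dx$. Then $\xi$ and $e^{i\alpha}$ depend continuously on the map, and
\begin{equation}\label{ellest}
|v-Q|\lesssim p^*,\qquad |\partial_x(v-Q)|\lesssim p^*+|p| .
\end{equation}
For a regular solution, with $\alpha$ chosen continuously in time,
\begin{equation}\label{crude}
|\Phi'|\lesssim e^{-2\xi}p^*(\xi).
\end{equation}
\end{lemma}
\begin{proof}
Choose $x_0$ with $v_3(x_0)=0$. Let $Q^0$ be the soliton with $Q^0(x_0)=v(x_0)$, and let $d=|v-Q^0|$. Both maps have unit length, and $Q^0$ has $\pp=0$, so
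$$\tfrac12\partial_xd^2=(v-Q^0)\cdot\pp-(v_3+Q^0_3)d^2 .$$
For $x\ge x_0$, and as long as $d\le\frac12$, we have $v_3+Q_3^0\ge2\tanh2(x-x_0)-\frac12$. Gronwall's inequality gives $d\lesssim p^*\lesssim\epsilon$, so the bound $d\le\frac12$ persists. The region $x\le x_0$ is symmetric.

The function $\xi\mapsto\int v_3\varphi(x-\xi)dx$, and its derivative, therefore differ by $O(p^*(\xi))$ from those for $Q^0$. The function for $Q^0$ is increasing, with a simple zero at $x_0$. This proves uniqueness and continuity, and shows that the parameters of $Q$ and $Q^0$ differ by $O(p^*(x_0))$. By \eqref{star}, $|Q-Q^0|\lesssim e^{-2|x-x_0|}p^*(x_0)\lesssim p^*(x)$. This is the first bound in \eqref{ellest}, and the second follows from the definition of $\pp$. For \eqref{crude}, differentiate the definitions of $\xi$ and $\alpha$, insert \eqref{vt}, and integrate by parts.
\end{proof}

\subsection{Estimates on $p$}
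The following lemma is proved in the appendix. It requires no bound on $\xi'$.

\begin{lemma}\label{led}
Let $I$ be a compact interval, $t_0\in I$, and $\xi\in C(I)$. Suppose that $g\in C(I;L^2)$, $e^{-x}g\in L^2(I;H^1)$, and
$$ig_t=H_0g+e^{-2x}\big(4(1-\tanh2(x-\xi(t)))g+F\big).$$
Then $\|g\|_{\cX(I)}\lesssim\|g(t_0)\|+\|F\|_{\cY(I)}$, with an absolute constant.
\end{lemma}

For a regular solution, we have $|v_3-Q_3|\lesssim\epsilon$ and $\|W\|_2\lesssim\|p\|_2+\|p\|_4^2$. Hence
$$\|(U-4(1-Q_3))g\|_{\cY}\lesssim\big(\epsilon+\|p\|_{\cX}+\|p\|_\cX^2\big)\|g\|_\cX .$$
Applying Lemma \ref{led} to \eqref{peq}, with a continuity argument in the length of $I$, we get
\begin{equation}\label{pX}
\|p\|_{\cX(I)}\lesssim\epsilon
\end{equation}
on every compact interval of existence. The same two inequalities then give, for $g$ with the regularity in Lemma \ref{led},
\begin{equation}\label{lin}
ig_t=H_0g+e^{-2x}(Ug+F)\quad\Longrightarrow\quad\|g\|_{\cX(I)}\lesssim\|g(t_0)\|+\|F\|_{\cY(I)} .
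\end{equation}

\subsection{The inner product with the zero mode}
In this subsection, $u$ is a regular solution. Fix a smooth real function $\chi$ with
\begin{equation}\label{chi}
\chi=1\text{ on }(-\infty,-1],\qquad \chi=0\text{ on }[1,\infty),\qquad \int e^{2x}\chi'dx=\int e^{-2x}\chi'dx=0 .
\end{equation}
For $V,V'\in\R^3$, let
$$\Omega_v(V)=\tfrac14\big((1+v_3)V^\perp-v^\perp V_3\big),\qquad V\wedge V'=\tfrac14\big(V_3V'^\perp-V^\perp V_3'\big).$$
On tangent vectors, $\Omega_v$ is the form $(1+|w|^2)^{-2}dw$. Define
\begin{align*}
B(t,X)&=\frac8\pi\int\Omega_Q(v-Q)\,\chi(x-X)\,dx,\\
\cR(t,X)&=e^{i\alpha}\Phi'+\partial_tB(t,X),\\
\cN(t,X)&=\int_{-\infty}^{\max(X,\xi)+1}\big(|p|^2+(p^*)^2\big)e^{-2x}dx .
\end{align*}
We note that
\begin{equation}\label{OmQ}
\Omega_Q(v-Q)=\frac{w-w_Q}{(1+|w|^2)(1+|w_Q|^2)},
\end{equation}
and that, by \eqref{star},
\begin{equation}\label{Nb}
e^{-2X}p^*(X)^2+e^{-2\xi}p^*(\xi)^2\lesssim\cN(t,X)\lesssim\|p(t)\|_{L^2_*}^2 .
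\end{equation}

\begin{lemma}\label{ident}
For all $X\in\R$,
\begin{align}
\cR&=-\frac{8i}{\pi}\int e^{-2x}\Omega_v(\pp)\,\chi'(x-X)\,dx+O\big(e^{-2\max(X,\xi)}p^*(\xi)+\cN(t,X)\big),\label{Rest}\\
|\partial_XB|&\lesssim\min(1,e^{2(X-\xi)})\,p^*(X),\label{BX}\\
|\partial_t\partial_XB|&\lesssim e^{-2\max(X,\xi)}p^*(X)+e^{-2|X-\xi|}e^{-2\xi}p^*(\xi).\label{BXt}
\end{align}
\end{lemma}
\begin{proof}
Divide \eqref{weq} by $(1+|w|^2)^2$, and use $w\bar w_x=w\bar P-2|w|^2$. The result is
\begin{equation}\label{law}
\Omega_v(v_t)=i\partial_x\big(e^{-2x}\Omega_v(\pp)\big)+\frac i4e^{-2x}v^\perp|\pp|^2 .
\end{equation}
After substituting \eqref{vt}, this is a polynomial identity in $(v,v_x,v_{xx})$, so it also holds where $v=-\kk$. Next,
$$\partial_t\big(\Omega_Q(v-Q)\big)=\Omega_v(v_t)-\Omega_Q(Q_t)-(v-Q)\wedge(v_t+Q_t).$$
We integrate this against $\chi(x-X)$. By \eqref{law}, the first term gives the integral in \eqref{Rest}, with an error $O(\cN)$. For the second term,
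$$\int_\R\Omega_Q(Q_t)\,dx=\Phi'\int_\R\frac{w_Q\,dx}{(1+|w_Q|^2)^2}=\frac\pi8e^{i\alpha}\Phi' ,$$
and inserting $\chi$ changes this by $O(|\Phi'|\min(1,e^{2(\xi-X)}))$. The term $(v-Q)\wedge v_t$ contributes $O(\cN)$, by \eqref{vt}, an integration by parts, and \eqref{ellest}. Since $|Q_t|\lesssim|\Phi'|e^{-2|x-\xi|}$, the last term contributes $O(|\Phi'|p^*(\xi))$. There are no boundary terms at $-\infty$, because $e^{-2x}(|v+\kk|+|v-Q|)|p|$ is integrable there. Now \eqref{crude} and \eqref{Nb} give \eqref{Rest}.

The other two bounds follow from $|\Omega_Q|+|\partial_x\Omega_Q|\lesssim\min(1,e^{2(x-\xi)})$, together with \eqref{ellest}, \eqref{vt} and \eqref{crude}.
\end{proof}

We define the corrected parameter $\Phi^\sharp(t,X)$ by
\begin{equation}\label{sharp}
\partial_X\Phi^\sharp=e^{-i\alpha^\sharp}\partial_XB,\qquad \alpha^\sharp=\im\Phi^\sharp,\qquad \Phi^\sharp(t,-\infty)=\Phi(t).
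\end{equation}
A regular solution has $p^*(X)\le Ce^X$ on compact time intervals. So, by \eqref{BX} and \eqref{BXt}, equation \eqref{sharp} has a unique solution, and it is $C^1$.

\begin{lemma}\label{nf}
Let $h(t,X)=\int_{-\infty}^X|\partial_XB(t,X')|dX'$. Then
$$|\Phi^\sharp-\Phi|\le h,\qquad |e^{i\alpha^\sharp}\partial_t\Phi^\sharp-\cR|\lesssim e^{3h}\cN .$$
\end{lemma}
\begin{proof}
The first bound is immediate. The function $Z=e^{i\alpha^\sharp}\partial_t\Phi^\sharp-\cR$ vanishes at $X=-\infty$, and
$$\partial_XZ=i(\partial_X\alpha^\sharp)(\cR+Z)-i(\partial_t\alpha^\sharp)\partial_XB .$$
So $|\partial_XZ|\le2|\partial_XB|(|\cR|+|Z|)$, and $|Z|\le2e^{2h}\int_{-\infty}^X|\partial_XB||\cR|\,dX'$. We insert \eqref{Rest} and \eqref{BX}. The integral in \eqref{Rest} is $O(e^{-2X'}p^*(X'))$, and contributes $O(\cN)$. By \eqref{star}, the next term contributes at most
$$Ce^{-2\xi}p^*(\xi)^2\int e^{-|X'-\xi|/2}dX'\lesssim\cN .$$
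The last term contributes $O(h\cN)$, since $\cN$ is nondecreasing in $X$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $\cE(I)=\int_I\|p\|_{L^2_*}^2dt$. By \eqref{pX}, $\cE(I)\lesssim\epsilon^2$.

\begin{lemma}\label{osc}
Let $u$ be a regular solution on a compact interval $I$, and let $L\ge3$. If $|I|\le e^{2L}$ and $\xi\ge-L$ on $I$, then
$$\osc_I\Phi\lesssim\log L+\frac{L}{\log L}\,\cE(I).$$
\end{lemma}
\begin{proof}
Let $J\subset I$ be an interval, and let $X=\frac12\log|J|\le L$. For $X'\le X$,
$$\sup_{t\in J}|\partial_XB(t,X')|^2\le e^{-2X'}\int_J|\partial_XB|^2dt+2\int_J|\partial_XB||\partial_t\partial_XB|\,dt .$$
By \eqref{BX}, \eqref{BXt} and \eqref{star}, the integral of the right side over $X'\le X$ is $O(\cE(J))$. By \eqref{BX}, the region $X'\le-L$ contributes $O(\epsilon)$ to $h$. Using Cauchy--Schwarz on the remaining region, we get
$$\sup_{t\in J}h(t,X)\le C_1\big(1+\sqrt{L\,\cE(J)}\big).$$
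Also, $|\cR|\lesssim e^{-X}\cN^{1/2}+\cN$ by \eqref{Rest} and \eqref{Nb}, so $\int_J|\cR(t,X)|dt\lesssim1$. Lemma \ref{nf} now gives
$$\osc_J\Phi\lesssim1+\sqrt{L\,\cE(J)}+e^{3C_1\sqrt{L\cE(J)}}\,\cE(J).$$
Divide $I$ into $O(1+L\,\cE(I)/\log^2L)$ intervals $J$ with $6C_1\sqrt{L\cE(J)}\le\log L$. On each of them, $\osc_J\Phi\lesssim\log L+\sqrt L\,\cE(J)$. Summing proves the lemma.
\end{proof}

Let $u$ be regular, and let $L$ be large, depending only on an upper bound for $|\Phi(0)|$. Then $\xi>-L$ on the part of $[0,e^{2L}]$ where $u$ exists. Indeed, applying Lemma \ref{osc} up to the first time at which $\xi=-L$ would give $L\lesssim L/\log L$. The same holds for negative times. By Theorem \ref{lwp} and density, all solutions with $\|p\|\le\epsilon$ are therefore global, and depend continuously on their data, uniformly on bounded time intervals.

We apply Lemma \ref{osc} on $D_l$, with $L=2^l$, for $l\ge l_0$, and once on $[0,e^{2^{l_0}}]$. This gives
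$$\sum_{l\ge l_0}l\,2^{-l}\osc_{D_l}\Phi\lesssim\sum_{l\ge l_0}\big(l^22^{-l}+\cE(D_l)\big)\lesssim1 .$$
Since $\sum_{l\ge j}l2^{-l}\lesssim j2^{-j}$ and $\int_{D_l}\frac{\log\log t}{t\log^2t}dt\approx l2^{-l}$, the integral in Theorem \ref{thm2} is bounded in terms of $|\Phi(0)|$. By Fatou's lemma, the bound extends to all solutions. The last assertion of the theorem holds because the integral over $[t,t^2]$ tends to zero. \qed

\medskip
Theorem \ref{thm2} shows that (i) implies (ii) in Theorem \ref{thm3}.

\section{Construction of the ansatz}\label{ansatz}
From now on, $T_0$ is large. Unless stated otherwise, constants may depend on the prescribed path, but not on $T_0$, on the final time $T$, or on the parameters introduced in Section \ref{choose}.

\subsection{The free wave}
For $z>0$, put $\zeta=z+it$, $\varrho=r\sqrt z/|\zeta|$, and
$$G_z(t)=\frac{z^2r^2}{\zeta^3}e^{-r^2/(4\zeta)} .$$
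Then $G_z$ solves $w_t=ie^{-2x}(w_{xx}-4w)$, and
\begin{equation}\label{gauss}
|G_z|=\frac{z}{|\zeta|}\varrho^2e^{-\varrho^2/4},\qquad |(\partial_x+2)G_z|=\Big|4-\frac{r^2}{2\zeta}\Big||G_z|\lesssim\varrho^2e^{-\varrho^2/8}.
\end{equation}
By a \emph{free wave} we mean a finite sum of time translates of functions
\begin{equation}\label{wL}
w_L(t)=\frac\pi{16}\int a(z)G_z(t)\frac{dz}{z},
\end{equation}
where $a$ is bounded and compactly supported in $(0,\infty)$. To a free wave we associate
$$P_L=(\partial_x+2)w_L,\qquad p_L=2P_L,\qquad \nu_L=-2w_L,\qquad u_L=2e^{2i\phi}w_L,\qquad \Theta_L(t)=-2\int\im(\bar w_L\partial_xw_L)\,dx .$$
Then $i\partial_tp_L=H_0p_L$ and $i\partial_tu_L+\Delta u_L=0$. We write $P_L=4\beta r^2+\beta_1r^4+O(r^6)$, and $b=\frac{32i}\pi\beta$. For the wave \eqref{wL},
\begin{equation}\label{b}
b(t)=\int a(z)\Gamma(z,t)\frac{dz}z,\qquad \Gamma(z,t)=\frac{2iz^2}{(z+it)^3},\qquad \int_0^\infty\Gamma(z,t)\,dt=1 .
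\end{equation}

\begin{lemma}\label{free}
The wave \eqref{wL} satisfies $\|P_L\|\lesssim\|a\|_{L^2(dz/z)}$. Suppose that $a$ vanishes on $(0,z_0)$. Fix $t$, put $\tau=|t|+z_0$, and suppose that $|a(z)|\lesssim\kappa\,(1+\tau/z)^{1/10}$. Then, at time $t$,
\begin{equation}\label{rad}
\begin{gathered}
|w_L|\lesssim\kappa,\qquad \|P_L\|_{L^6_*}\lesssim\kappa\tau^{-1/6},\qquad |w_L|+|P_L|\lesssim\frac{\kappa r^2}{\tau},\\
|\beta_1|\lesssim\frac{\kappa}{\tau^2},\qquad |P_L-4\beta r^2-\beta_1r^4|\lesssim\frac{\kappa r^6}{\tau^3}.
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
The norm $\|P_L\|$ is conserved, and at $t=0$ the bound follows from Young's inequality. For $z\ge z_0$, we have $|\zeta|\approx z+\tau$, so
$$\int|a(z)|\Big(\frac z{|\zeta|^2}\Big)^{\gamma}\frac{dz}{z}\lesssim\kappa\tau^{-\gamma},\qquad \gamma=\tfrac16,\,1,\,2 .$$
With \eqref{gauss} and Minkowski's inequality, the cases $\gamma=\frac16$ and $\gamma=1$ give the second and third bounds. The case $\gamma=2$ gives the last two, since $(4-2y)e^{-y}=4-6y+O(|y|^2)$ for $\re y\ge0$. For the first bound, use $|G_z|\lesssim z/\tau$ when $z\le\tau$, and $\varrho^2\approx r^2/z$ when $z\ge\tau$.
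\end{proof}

\subsection{The final data}
Given a free wave with $\|p_L\|\le\epsilon$, a number $\Phi_\infty\in\C$, and a time $T$, let $u$ be the solution with
\begin{equation}\label{data}
w(T)=\frac{e^{\Phi_\infty}}{r^2}+w_L(T).
\end{equation}
It is regular. Since $P(T)=P_L(T)$, we have $|p(T)|\le|p_L(T)|$, so $E(u)\le8\pi+\pi\|p_L\|^2$.

Let $T\to\infty$ with the free wave and $\Phi_\infty$ fixed. In this paragraph, constants depend on them. By \eqref{gauss}, $p(T)$ and $p_L(T)$ are $O(1/T)$ in $L^2(dx)$ on $r\le\sqrt T$. On $r\ge\sqrt T$, the function $w(T)$ is $O(1/T)$ in $L^2(dx)\cap L^\infty$, so $\Theta=O(1/T)$ there. By \eqref{Theta}, $\|p(T)-p_L(T)\|=O(1/T)$. Also, $\Phi(T)=\Phi_\infty+O(1/T)$ for the appropriate branch of $\alpha$. These bounds are uniform over each finite dimensional family used below. We always take $T$ so large that
\begin{equation}\label{Tlarge}
\|p(T)-p_L(T)\|+|\Phi(T)-\Phi_\infty|\le\log^{-2}T,\qquad |\xi(T)|<\tfrac1{20}\log T .
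\end{equation}

\subsection{The equation for $\Phi$ resulting from the ansatz}
Let $\kappa(t)$ be nonincreasing and let $\tau(t)$ be 1-Lipschitz on $[T_0,\infty)$, with
\begin{equation}\label{kt}
\frac1{\log t}\le\kappa\le\frac1{\sqrt{\log t}},\qquad t^{1/5}\le\tau\le t,\qquad \int_{T_0}^\infty\frac{\kappa^2}{\tau}\,dt\le1 .
\end{equation}

\begin{proposition}\label{main}
Suppose that the free wave in \eqref{data} satisfies \eqref{rad} at each $t\ge T_0$, with $\kappa(t)$ and $\tau(t)$. Suppose that $T_0\le t_*<T$, and that
\begin{equation}\label{boot}
|\xi(t)|\le\tfrac1{20}\log t,\qquad t_*\le t\le T .
\end{equation}
Then, on $[t_*,T]$,
\begin{equation}\label{close}
\|p-p_L\|_{\cX([t,T])}\lesssim\kappa(t)^2,\qquad \|u(t)-Q_{\lambda(t),\alpha(t)}-(u_L(t),0)\|_{\dot H^1}\lesssim\kappa(t)+\|w_L(t)\| .
\end{equation}
Moreover, there is a Lipschitz function $\Psi$ on $[t_*,T]$ with
\begin{equation}\label{ode}
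|\Psi-\Phi|\lesssim\kappa,\qquad \Psi'=e^{i(\Theta_L-\im\Psi)}b+\cF .
\end{equation}
If $I=[t_1,t_2]\subset[t_*,T]$, $t_2\le t_1^2$, and $\Lambda=1+\int_Idt/\tau$, then
\begin{equation}\label{F}
\int_I|\cF|\,dt\lesssim\kappa(t_1)^2\big(\Lambda\log^{-1/3}t_1+\Lambda^{1/2}\log^{1/3}t_1\big).
\end{equation}
\end{proposition}
\begin{proof}
We use repeatedly that any negative power of $t$ is smaller than any fixed power of $\kappa$.

\emph{Step 1: The estimate on $\tilde p=p-p_L$.} This function solves the equation in \eqref{lin}, with $F=Up_L$. Put $\mathcal A(g)=(1+\cH)(|g|^2+(g^*)^2)$. From $1-v_3=\frac12|v-\kk|^2$, $|\nu|=|v^\perp|$, and \eqref{ellest}, we get
$$|U|\lesssim\min(1,\lambda^2/r^2)+\mathcal A(p_L)+\mathcal A(\tilde p).$$
By \eqref{rad} and H\"older's inequality,
$$\|\min(1,\lambda^2/r^2)p_L\|_{L^2_*}^2\lesssim\frac{\kappa^2\lambda^2}{\tau^2}\lesssim\frac{\kappa^6}\tau,\qquad \|\mathcal A(p_L)p_L\|_{L^2_*}^2\lesssim\|p_L\|_{L^6_*}^6\lesssim\frac{\kappa^6}\tau .$$
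By \eqref{pX} and the free Strichartz estimate,
$$\|\mathcal A(\tilde p)p_L\|_{4/3}\lesssim\|\tilde p\|_4^2\|p_L\|_4\lesssim\epsilon^2\|\tilde p\|_4,$$
with an absolute constant, so this term can be absorbed. With \eqref{Tlarge} and \eqref{kt}, we obtain the first bound in \eqref{close}. In particular, $\tilde\cN=\|\tilde p\|_{L^2_*}^2$ satisfies $\int_t^T\tilde\cN\lesssim\kappa(t)^4$.

\emph{Step 2: Estimates at a fixed time.} Define
$$\delta=\log^{-1/3}t,\qquad e^{X(t)}=\delta\sqrt\tau,\qquad X_0=\tfrac1{15}\log t .$$
Both $e^{\xi-X_0}$ and $e^{X_0-X}$ are bounded by negative powers of $t$. We use the pointwise bound in \eqref{rad} for $r\le\sqrt\tau$, and the $L^6_*$ bound for $r\ge\sqrt\tau$, to get
\begin{equation}\label{pLstar}
p_L^*\lesssim\kappa\,(r/\sqrt\tau)^{3/2},\qquad r\le\sqrt\tau .
\end{equation}
Consequently,
\begin{equation}\label{hN}
\cN(t,X)\lesssim\frac{\kappa^2\delta}{\tau}+\tilde\cN,\qquad h(t,X)\lesssim\kappa+\sqrt{\log t}\,\|\tilde p\|\lesssim\kappa .
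\end{equation}

On $[X_0,\infty)$, we have $v_3\ge\frac12$, and $\nu$ is $O(\epsilon)$ in $L^2\cap L^\infty$. By \eqref{frame}, $\tilde\nu=\nu-\nu_L$ solves
$$\tilde\nu_x+2\tilde\nu=-\tilde p+(1-v_3)(p+2\nu),\qquad 0\le1-v_3\lesssim\kappa^2+|\tilde\nu|^2 .$$
Also, $|\tilde\nu(X_0)|\lesssim\kappa^2$, by \eqref{ellest}, \eqref{rad} and \eqref{pLstar}. Integrating, and absorbing the term $\epsilon\|\tilde\nu\|_{L^\infty}^2$, we get
\begin{equation}\label{nut}
\|\tilde\nu\|_{L^2\cap L^\infty([X_0,\infty))}\lesssim\kappa^2 .
\end{equation}
So, on $[X_0,\infty)$, we have $|w|\lesssim\kappa$, and $\|w\|_{L^2}+|\Theta|\lesssim\kappa+\|w_L\|$. By \eqref{Theta}, $\pp-(p_L,0)$ is $O(\kappa+\|w_L\|)$ in $L^2$ on this half line. On $(-\infty,X_0]$, the functions $p$, $p^*$, $p_L$ and $w_L$ are $O(\kappa^2)$ in $L^2$. The squared $\dot H^1$ norm of an equivariant function with profile $V$ is $2\pi(\|V_x\|^2+4\|V^\perp\|^2)$. So these facts and \eqref{ellest} give the second bound in \eqref{close}.

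Since $\Theta_L=\frac12\int\im(\bar\nu_Lp_L)dx$, formulas \eqref{Theta}, \eqref{nut} and \eqref{rad} show that $\Theta=\Theta_L+O(\kappa^2)$ on $|x-X|\le1$. On this interval, therefore,
\begin{equation}\label{PPL}
|P-e^{i\Theta_L}P_L|+|\Omega_v(\pp)-e^{i\Theta_L}P_L|\lesssim\kappa^3\delta^2+|\tilde p| .
\end{equation}

\emph{Step 3: The equation for $\Psi$.} Put $\Psi(t)=\Phi^\sharp(t,X(t))$. By Lemma \ref{nf} and \eqref{hN}, $|\Psi-\Phi|\lesssim\kappa$, and
$$e^{i\im\Psi}\Psi'=\cR+X'\partial_XB+O(\cN).$$
We insert \eqref{PPL} and the expansion of $P_L$ into \eqref{Rest}. The term $\beta_1r^4$ drops out by \eqref{chi}. Using \eqref{pLstar} for the term $e^{-2X}p^*(\xi)$, we get
$$\cR=e^{i\Theta_L}b+O\Big(\frac{\kappa\delta^4+\kappa^3}{\tau}+e^{-X}\tilde\cN^{1/2}+\cN\Big).$$
Let $\chi_1(x)=\int_{-\infty}^xe^{2(x-y)}\chi'(y)dy$. By \eqref{chi}, $\chi_1$ is supported in $[-1,1]$, and $\int e^{2x}\chi_1dx=0$. So \eqref{OmQ} gives
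$$\partial_XB=-\frac8\pi\int w\,\chi'(x-X)dx+O(\kappa^3)=\frac8\pi\int P\,\chi_1(x-X)dx+O(\kappa^3)=O\big(\kappa\delta^4+\kappa^3+e^X\tilde\cN^{1/2}\big).$$
Finally, $|X'|\lesssim1/\tau\le e^{-2X}$, and $\kappa\delta^4+\kappa^3\lesssim\kappa^2\delta$ by \eqref{kt}. Hence
$$|\cF|\lesssim\frac{\kappa^2\delta}\tau+\frac{\tilde\cN^{1/2}}{\delta\sqrt\tau}+\tilde\cN ,$$
and \eqref{F} follows from Cauchy--Schwarz and Step 1.
\end{proof}

If $\tau\gtrsim t$ on an interval $[t_1,t_2]\subset[t_*,T]$ of any length, we can sum \eqref{F} over its intersections with the $D_l$. Since $\kappa^2\le1/\log t$, this gives
\begin{equation}\label{F2}
\int_{t_1}^{t_2}|\cF|\,dt\lesssim\log^{-1/6}t_1 .
\end{equation}

\section{Choosing the radiation}\label{choose}
\subsection{The paths of Theorem \ref{thm1}}
We may assume that $\mu<1$. Put
$$\Phi_0=2\log\lambda_0+i\alpha_0,\qquad \kappa(t)=\log^{-\mu}t,\qquad \tau(t)=t,\qquad t_j=2^jT_0 .$$
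Fix $N\ge1$. For $\omega_0,\dots,\omega_{N-1}$ in the closed unit disk, define $w_L$ by \eqref{wL}, with
$$a(z)=\omega_j\,z\,\Phi_0'(z),\qquad t_j\le z<t_{j+1},\quad 0\le j<N,$$
and $a=0$ elsewhere. Conditions \eqref{kt} hold. By Lemma \ref{free}, so does \eqref{rad}, and $\|p_L\|^2\lesssim\log^{1-2\mu}T_0$. We take $T_0$ so large that $\pi\|p_L\|^2\le\eta/2$. Let $u$ be given by \eqref{data}, with $\Phi_\infty=\Phi_0(t_N)$ and $T>t_N$.

\begin{proposition}\label{slow}
Let $c=\min(\frac16,2\mu-1)$. The $\omega_j$ can be chosen so that \eqref{boot} holds with $t_*=T_0$, and
$$|\Phi(t)-\Phi_0(\min(t,t_N))|\lesssim\log^{-c}t,\qquad T_0\le t\le T .$$
\end{proposition}
\begin{proof}
The map
$$(\omega_j)\mapsto\big(e^{i(\alpha(t_j)-\Theta_L(t_j))}\big)$$
is continuous from the closed polydisk to itself. By Brouwer's theorem, it has a fixed point, which we choose. Let $t_*\ge T_0$ be the least time for which \eqref{boot} holds. It suffices to prove the estimate on $[t_*,T]$, since $\Phi_0=o(\log t)$ then forces $t_*=T_0$.

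The equation for $w_L$ gives $\Theta_L'=4\int e^{-2x}(|\partial_xw_L|^2-4|w_L|^2)dx$. By \eqref{rad}, and H\"older's inequality on $r\ge\sqrt t$, we have $|\Theta_L'|\lesssim\kappa^2/t$ and $|b|\lesssim\kappa/t$. By \eqref{F}, the integral of $|\cF|$ over a subinterval of $[t,2t]$ is $O(\kappa(t))$. So $\gamma=\im\Psi-\Theta_L$ satisfies
$$|\gamma(s')-\gamma(s)|\lesssim\kappa(s)\big(1+\log(s'/s)\big),\qquad t_*\le s\le s'\le T .$$
Write $\omega(z)=\omega_j$ on $[t_j,t_{j+1})$. For $2t_*\le z<t_N$, the fixed point property gives $\omega(z)=e^{i\gamma(z)}+O(\kappa(z))$. By \eqref{ode}, \eqref{b} and \eqref{F2},
$$\Psi(T)-\Psi(t)=\int_{T_0}^{t_N}\Phi_0'(z)\Big(\int_t^T\omega(z)e^{-i\gamma(s)}\Gamma(z,s)\,ds\Big)dz+O(\log^{-1/6}t).$$
We have $|\Gamma(z,s)|\lesssim z^2/(z+s)^3$. So the inner integral is $O(z^2/t^2)$ for $z\le2t$. For $z\ge2t$, it equals
$$1+O\big(t/z+z^2/T^2+\kappa(z)\big).$$
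Therefore,
$$\Psi(T)-\Psi(t)=\Phi_0(t_N)-\Phi_0(\min(t,t_N))+O\Big(\kappa(t)+\int_t^\infty\kappa(z)^2\frac{dz}z+\log^{-1/6}t\Big).$$
Together with \eqref{Tlarge} and $|\Psi-\Phi|\lesssim\kappa$, this proves the estimate.
\end{proof}

We also record that
\begin{equation}\label{wdecay}
\|w_L(t)\|\lesssim\log^{\frac12-\mu}t .
\end{equation}
This follows from \eqref{gauss}, by Minkowski's inequality for $z\le t$ and Young's inequality for $z\ge t$.

\subsection{The effect of one burst}
In this subsection, $s$ is large, $n=\log s$, and $\kappa$ is a constant:
$$z_1=s^{1/4},\qquad z_2=s^{1/2},\qquad \tfrac54\log n\le K\le2\log n,\qquad \kappa=\frac{4K}{n},\qquad b_0(t)=\kappa\int_{z_1}^{z_2}\Gamma(z,t)\frac{dz}z .$$

\begin{lemma}\label{burst}
Let $|\omega|=1$, and let $\Psi$ solve $\Psi'=\omega e^{-i\im\Psi}b_0+\cF$ on $[-s/2,s/2]$, with $\int|\cF|\le\kappa$. Let $\sigma\in\{1,-1\}$, and suppose that $|\omega+e^{i\im\Psi(-\sigma s/2)}|\le1$. Then
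$$\re\Psi(s/2)-\re\Psi(-s/2)=2\sigma\Big(K-\log\frac{n}{\log n}\Big)+O(1).$$
\end{lemma}
\begin{proof}
Integrating in $z$, we find
$$b_0(t)=\frac\kappa{z_1}g\Big(\frac t{z_1}\Big)-\frac\kappa{z_2}g\Big(\frac t{z_2}\Big),\qquad g(t)=\frac{t}{1+t^2}+\frac{2t+2i}{(1+t^2)^2}.$$
Thus $\int\im g=\pi$, and $\re b_0=-A'$ for a function
$$A(t)=\frac\kappa2\log\frac{z_2^2+t^2}{z_1^2+t^2}+O(\kappa).$$
The main term of $A$ is even, and decreases from $K$ to $0$ on $[0,\infty)$. Reversing time only changes the sign of $\im b_0$, and complex conjugation restores it. So we may take $\sigma=1$. Subtracting $\int\re\cF$ from $\Psi$, we may also assume that $\re\cF=0$.

Let $y=\omega^{-1/2}e^{\Psi/2}$. It solves the real linear equation $y'=\frac12b_0\bar y+\frac12\cF y$. The functions $Y_1=e^{A/2}\re y$ and $Y_2=e^{-A/2}\im y$ satisfy
$$Y_1'=c_-e^AY_2,\qquad Y_2'=c_+e^{-A}Y_1,\qquad c_\pm=\tfrac12(\im b_0\pm\im\cF),\qquad \int|c_\pm|\lesssim\kappa .$$
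By hypothesis, $y(-s/2)$ makes an angle of at most $\pi/6$ with the imaginary axis. Also, $A(\pm s/2)=O(\kappa)$. After multiplying $y$ by a real constant, we have $Y_2(-s/2)=1$ and $|Y_1(-s/2)|\le1$.

On $[-s/2,0]$, the function $A$ is increasing up to $O(\kappa)$. Hence, with suprema over this interval,
$$\sup e^{-A}|Y_1|\lesssim1+\kappa\sup|Y_2|,\qquad \sup|Y_2-1|\lesssim\kappa\sup e^{-A}|Y_1| .$$
So $Y_2=1+O(\kappa)$ there. Let $M=\sup_{[-s/2,s/2]}|Y_1|$. On $[0,s/2]$, the function $A$ is decreasing up to $O(\kappa)$, so $e^{A(t)}|Y_2(t)-Y_2(0)|\lesssim\kappa M$. It follows that, on the whole interval,
$$Y_1(t)=\int_{-s/2}^tc_-e^A+O(1+\kappa^2e^K+\kappa^2M).$$
Since $\kappa e^K\ge n^{1/4}$, we conclude that $M\lesssim\kappa e^K$, and that the error is $o(\kappa e^K)$ as $s\to\infty$.

We compute the integral at $t=s/2$. By dominated convergence, the $z_1$ term of $\im b_0$ contributes $(\frac\pi2+o(1))\kappa e^K$. The $z_2$ term contributes $o(\kappa e^K)$, since its integral over $|t|\le\sqrt{z_1z_2}$ is $o(\kappa)$, and $A\le K/2+O(\kappa)$ elsewhere. The contribution of $\cF$ is at most $(\frac12+o(1))\kappa e^K$ in absolute value. Hence $Y_1(s/2)\approx\kappa e^K$, while $|Y_2(s/2)|\lesssim1+\kappa M$. So $|y(s/2)|\approx\kappa e^K|y(-s/2)|$. This proves the lemma, since $\kappa\approx\log n/n$.
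\end{proof}

\subsection{The paths of Theorem \ref{thm3}}
Assume \eqref{crit}, and put $f=2\log\lambda_0$. If $f$ is bounded, a soliton satisfies (i). Otherwise, $\sigma f\to+\infty$ for some $\sigma\in\{1,-1\}$. By monotonicity, \eqref{crit} implies
$$\sum_l l\,2^{-l}\osc_{D_l}f<\infty,\qquad f(t)=o(\log t).$$
Choose $s_1=2T_0<s_2<\cdots$ with
$$f(s_{j+1})=f(s_j)+\sigma\log n_j,\qquad n_j=\log s_j .$$
Since $|f'|\lesssim1/t$, we have $s_{j+1}\ge4s_j$. The interval $D_l$ contains $O(1+l^{-1}\osc_{D_l}f)$ of the $s_j$. Therefore,
\begin{equation}\label{cost}
\sum_{j\ge1}\frac{\log^2n_j}{n_j}\to0\qquad\text{as }T_0\to\infty .
\end{equation}

Fix $N\ge1$. For $1\le j\le N$, take parameters $|\omega_j|\le1$ and $K_j\in[\frac54\log n_j,2\log n_j]$, and put
$$\kappa_j=\frac{4K_j}{n_j},\qquad w_j(t)=\frac\pi{16}\,\omega_j\kappa_j\int_{s_j^{1/4}}^{s_j^{1/2}}G_z(t-s_j)\frac{dz}z,\qquad w_L=\sum_{j=1}^Nw_j .$$
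Let $P_j$ and $b_j$ be the quantities associated to $w_j$. The intervals $I_j=[t_j^-,t_j^+]=[s_j/2,3s_j/2]$ are disjoint. We take
$$\kappa(t)=\frac{\log\log t}{\log t},\qquad \tau(t)=\min\Big(t,\ \min_{j\le N}\big(|t-s_j|+s_j^{1/4}\big)\Big).$$
Then $\int_{I_j}dt/\tau\lesssim n_j$, and $\tau\approx t$ outside of the $I_j$. So \eqref{kt} follows from \eqref{cost}.

\begin{lemma}\label{sum}
This free wave satisfies \eqref{rad} for $t\ge T_0$. Moreover, for $1\le J\le N$,
\begin{equation}\label{orth}
\Big\|\sum_{j=J}^NP_j\Big\|^2\lesssim\sum_{j\ge J}\frac{\log^2n_j}{n_j},\qquad \sum_{j:\,t\notin I_j}|b_j(t)|\lesssim t^{-2},\qquad \int|b_j|\,dt\lesssim K_j,\qquad \sup_{I_j}|\Theta_L|\lesssim\kappa_j^2\sqrt{n_j}.
\end{equation}
\end{lemma}
\begin{proof}
If $t\in I_j$, Lemma \ref{free} gives \eqref{rad} for $w_j$. If $t\notin I_j$, then $|t-s_j|\gtrsim\max(t,s_j)$, and Lemma \ref{free} applies to $w_j$ with $(s_j^{1/2}/\max(t,s_j))^{1/10}$ in place of $\kappa$. The sum of these numbers is $O(t^{-1/20})$. This proves \eqref{rad}. The bounds on $b_j$ follow from \eqref{b}.

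We have $\|P_j\|^2\lesssim\kappa_j^2n_j$. For $i<j$, the inner product of $P_i$ and $P_j$ is independent of time. At $t=s_j$, we have $|P_i|\lesssim r^2/s_j$ and $\int r^2|P_j|dx\lesssim s_j^{1/2}$. So the inner product is $O(s_j^{-1/2})$. Since $j\lesssim n_j$, the first bound in \eqref{orth} follows.

For $t\in I_j$, \eqref{gauss} gives $\|w_L-w_j\|\lesssim t^{-1/2}$. After an integration by parts, we may thus replace $w_L$ by $w_j$ in $\Theta_L$, with an error $O(t^{-1/2})$. It then suffices to take $\omega_j=1$. Since $G_z(0)$ is real, $\|\im G_z(t)\|\lesssim\min(|t|/z,z/|t|)$. Hence $\|\im w_j\|\lesssim\kappa_j$, and
$$\Big|\int\im(\bar w_j\partial_xw_j)\,dx\Big|\le2\|\im w_j\|\,\|\partial_xw_j\|\lesssim\kappa_j^2\sqrt{n_j}.$$
\end{proof}

We take $T_0$ so large that $\pi\|p_L\|^2\le\eta/2$. Let $u$ be given by \eqref{data}, with $\Phi_\infty=f(s_{N+1})$ and $T>s_{N+1}$.

\begin{proposition}\label{fast}
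The $(\omega_j,K_j)$ can be chosen so that \eqref{boot} holds with $t_*=T_0$, and
$$|\re\Phi(t)-f(\min(t,s_{N+1}))|\lesssim\log\log t,\qquad T_0\le t\le T .$$
\end{proposition}
\begin{proof}
Let $\omega_j'=-e^{i\alpha(s_j-\sigma s_j/2)}$. Let $K_j'$ be the point of $[\frac54\log n_j,2\log n_j]$ nearest to
\begin{equation}\label{Kj}
\log\frac{n_j}{\log n_j}+\frac\sigma2\big(\re\Phi(t_j^+)-f(s_j)\big).
\end{equation}
By Brouwer's theorem, $(\omega_j,K_j)\mapsto(\omega_j',K_j')$ has a fixed point, which we choose. As before, let $t_*\ge T_0$ be the least time for which \eqref{boot} holds. Since $f=o(\log t)$, it suffices to prove the estimate on $[t_*,T]$.

By \eqref{ode}, \eqref{F2} and \eqref{orth}, the oscillation of $\Phi$ is at most $1$ on each component of $[t_*,T]\setminus\bigcup I_j$. On $I_j\cap[t_*,T]$, we write $\Psi'=e^{-i\im\Psi}b_j+\cF_j$. By \eqref{F} and \eqref{orth},
$$\int|\cF_j|\,dt\lesssim\kappa_j^2n_j^{5/6}+\kappa_j^2n_j^{1/2}K_j+s_j^{-1}=o(\kappa_j).$$
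In particular, the oscillation of $\Phi$ on this interval is $O(\log n_j)$.

We claim that there is an absolute constant $C_2$ such that
\begin{equation}\label{ind}
|\re\Phi(t_j^-)-f(s_j)|\le C_2\qquad\text{whenever }I_j\subset[t_*,T].
\end{equation}
We use downward induction on $j$. By the claim for $j+1$, or by \eqref{Tlarge} if $j=N$, we have $|\re\Phi(t_j^+)-f(s_{j+1})|\le C_2+2$. So the number \eqref{Kj} equals $(\frac32+o(1))\log n_j$, and therefore equals $K_j$. The choice of $\omega_j$, and the bound $|\Psi-\Phi|\lesssim\kappa$, allow us to apply Lemma \ref{burst}. It gives
$$\re\Phi(t_j^+)-\re\Phi(t_j^-)=2\sigma\Big(K_j-\log\frac{n_j}{\log n_j}\Big)+O(1)=\re\Phi(t_j^+)-f(s_j)+O(1).$$
The constant in $O(1)$ does not depend on $C_2$, so \eqref{ind} follows.

The proposition follows from \eqref{ind}, \eqref{Tlarge} and the two oscillation bounds, since $f$ varies by $\log n_j$ on $[s_j,s_{j+1}]$.
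\end{proof}

\section{The limiting solution, and its decomposition as in Theorem \ref{thm1}}\label{limit}
Fix $T_0$, and let $u_N$ be the solutions from Proposition \ref{slow}, or those from Proposition \ref{fast}. We pass to a subsequence along which each parameter $\omega_j$, $K_j$ converges. By Lemma \ref{free}, or by \eqref{orth}, the free waves $p_{L,N}$ then converge in $L^2(dx)$, and $u_{L,N}$ converges in $\dot H^1$ to a free solution $u_L$.

\begin{lemma}
A subsequence of $u_N(T_0)$ converges in $\Sigma$.
\end{lemma}
\begin{proof}
Consider the pairs $(\nu_N,v_{3,N})$ on a compact set in $(t,x)$. By \eqref{vt}, \eqref{frame} and \eqref{pX}, they are bounded in $L^\infty_tH^1_x$, and their time derivatives are bounded in $L^2_tH_x^{-1}$. So, along a subsequence,
$$d_{NM}=|\nu_N-\nu_M|+|v_{3,N}-v_{3,M}|$$
tends to zero locally uniformly as $N,M\to\infty$.

Fix $I=[T_0,t_1]$, on which the $\Phi_N$ are uniformly bounded. For large $|x|$, \eqref{ellest} gives $d_{NM}\lesssim\epsilon$. Hence $\limsup_{N,M}\|d_{NM}\|_{L^\infty(I\times\R)}\lesssim\epsilon$. The difference $p_N-p_M$ solves the equation in \eqref{lin}, with $U=U_N$ and $F=(U_N-U_M)p_M$. By \eqref{peq} and \eqref{pX},
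$$\|p_N-p_M\|_{\cX(I)}\lesssim\|p_N(t_1)-p_M(t_1)\|+\epsilon\|p_N-p_M\|_{\cX(I)}+\|d_{NM}\,p_M\|_2 .$$
Let $\Delta=\limsup_{N,M}\|p_N-p_M\|_{\cX(I)}$, which is finite. For fixed $J$,
$$\|d_{NM}\,p_M\|_2\le\|d_{NM}\|_{L^\infty}\|p_M-p_J\|_2+\|d_{NM}\,p_J\|_2 ,$$
and the last term tends to zero by dominated convergence. We let $N,M\to\infty$, and then $J\to\infty$. Using \eqref{close} at time $t_1$, we get
$$\Delta\le C\kappa(t_1)^2+C_3\epsilon\Delta,$$
where $C_3$ is absolute. So $\Delta\lesssim\kappa(t_1)^2$. Since $t_1$ is arbitrary, $p_N(T_0)$ is a Cauchy sequence in $L^2(dx)$.

At $t=T_0$, the frames $(v_N,e_N)$ are bounded in $H^1_{loc}$, so a subsequence converges locally uniformly. Then $\pp_N$ converges in $L^2$. By \eqref{ellest}, $|v_N^\perp|\le C(e^{-2|x|}+p_N^*)$, and the right side converges in $L^2$. Hence $v_N^\perp$ and $\partial_xv_N=\pp_N+2(\kk-v_{3,N}v_N)$ converge in $L^2$.
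\end{proof}

Let $u$ be the global solution whose value at $T_0$ is this limit. Then $E(u)\le8\pi+\eta/2$. By continuous dependence, $u_N(t)\to u(t)$ in $\Sigma$ for every $t$. Along a further subsequence, $\Phi_N(t)\to\Phi(t)$, for a suitable branch of $\alpha$.

In the setting of Proposition \ref{fast}, we obtain
$$|\log\lambda(t)-\log\lambda_0(t)|\lesssim\log\log t,\qquad t\ge T_0 .$$
So (ii) implies (i), and Theorem \ref{thm3} is proved.

In the setting of Proposition \ref{slow}, we obtain $|\Phi(t)-\Phi_0(t)|\lesssim\log^{-c}t$. The solitons depend on $\Phi$ in a Lipschitz manner in $\dot H^1$. So \eqref{close} and \eqref{wdecay} give
$$\|u(t)-Q_{\lambda_0(t),\alpha_0(t)}-(u_L(t),0)\|_{\dot H^1}\lesssim\log^{-c}t+\log^{\frac12-\mu}t .$$
This proves Theorem \ref{thm1}. \qed

\appendix
\section{Proof of Lemma \ref{led}}
Let $D=-i\partial_x$, so that $H_0=De^{-2x}D$. Let $V=4e^{-2x}(1-Q_3)$, where $Q_3=\tanh2(x-\xi)$. We use the multiplier
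$$M=m(D),\qquad m(k)=R\arctan(k/R),$$
where $R\ge4$ is a large constant. It does not depend on $\xi$. For a function $F(x)$, the operator $i[F,M]$ has kernel
$$-\frac{F(x)-F(y)}{x-y}\cdot\frac R2e^{-R|x-y|}.$$
We first compute with $g\in C_c^\infty$, and put $\tilde g=e^{-x}g$.

For $F=e^{-2x}$, the first factor in the kernel is $e^{-x-y}\int_{-1}^1e^{\theta|x-y|}d\theta$. Hence $i[e^{-2x},M]=e^{-x}m_1(D)e^{-x}$, where
$$m_1(k)=\int_{-1}^1\frac{R(R-\theta)}{(R-\theta)^2+k^2}\,d\theta\ge\frac{c}{1+k^2},$$
and $c>0$ is independent of $R$. Since $e^{-x}Dg=(D-i)\tilde g$, we get $\langle i[H_0,M]g,g\rangle\ge c\|\tilde g\|^2$.

Next, $-V'=e^{-2x}\psi^2$, where $\psi=(8(1-Q_3)(2+Q_3))^{1/2}$ is bounded and Lipschitz, uniformly in $\xi$. Therefore,
$$-\frac{V(x)-V(y)}{x-y}=e^{-x-y}\Big(\psi(x)\psi(y)+O\big(|x-y|e^{|x-y|}\big)\Big).$$
The main term gives a nonnegative form, since $e^{-R|x|}$ has a positive Fourier transform. By Schur's test, the error contributes $O(R^{-1}\|\tilde g\|^2)$. Fixing $R$ large, we obtain
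\begin{equation}\label{comm}
\langle i[H_0+V,M]g,g\rangle\ge\tfrac c2\|g\|_{L^2_*}^2\qquad\text{for all }\xi .
\end{equation}

For $0\le\theta\le1$, the operator $e^{-\theta x}Me^{\theta x}=m(D-i\theta)$ is a Mikhlin multiplier. So $M$ is bounded on $L^2(dx)$, $L^2_*$, $L^4_*$, and on the form domain $\{g:e^{-x}g\in H^1\}$. Thus \eqref{comm} extends to this domain, and we may differentiate $\langle Mg,g\rangle$ and $\|g\|^2$ along the solution in the lemma. Integrating in time gives
\begin{equation}\label{A2}
\sup_I\|g\|^2+\|g\|_2^2\lesssim\|g(t_0)\|^2+\|F\|_\cY\|g\|_\cX .
\end{equation}
The same computation with $V=0$ shows that $\|e^{-itH_0}g_0\|_2\lesssim\|g_0\|$.

The map $g\mapsto e^{i\phi}g/r$ conjugates $H_0$ to $-\Delta$ on $\R^2$. Up to constants, it takes $\|\cdot\|$ to the $L^2(\R^2)$ norm, and $\|\cdot\|_4$ to the $L^4(I\times\R^2)$ norm. By the Strichartz estimates, the free Duhamel integral of $e^{-2x}F$ is bounded in $\|\cdot\|_4$ by $C\|F\|_{4/3}$. It is also bounded by $C\|F\|_2$. This follows from the homogeneous Strichartz estimate, the dual of the estimate for $e^{-itH_0}$ just obtained, and the Christ--Kiselev lemma \cite{ck}, which applies since $2<4$. Treating $Vg$ as a source term, we get
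$$\|g\|_4\lesssim\|g(t_0)\|+\|F\|_\cY+\|g\|_2 .$$
Together with \eqref{A2}, this proves the lemma. \qed

\end{document}
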